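# Radial projections without sum–product: a short proof of the Liu–Shen theorem in sharp form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Shen proved that a planar Borel set $E$, not contained in a line and with $0<\dim E<2$, determines a set of directions of dimension at least $\frac12\dim E+\epsilon_0$. We give a short proof by differentiation of measures. It uses no discretization and no additive combinatorics. It yields the sharp bound $\min\{\dim E,1\}$, as well as their pinned theorem. An independent last section gives a direct proof of their four-pencil estimate.

## 1. Introduction

Throughout, $\dim$ is Hausdorff dimension and $\ell_{xy}$ is the line through $x\ne y$. We write $\pi^x(w)=(w-x)/|w-x|$, and $\pi^x(E)$ means $\pi^x(E\setminus\{x\})$. The direction set of $E$ is $S(E)=\bigcup_{x\in E}\pi^x(E)$.

**Theorem A.** *Let $E\subset\mathbb R^2$ be a Borel set not contained in a line, with $\tau:=\min\{\dim E,1\}>0$.*

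*(a) $\dim S(E)\ge\tau$.*

*(b) Let $F\subset\mathbb R^2$ be Borel with $\dim F>0$, and let $0<u<\tau$. Then $\dim\pi^y(E)\ge u$ for some $y\in F$, or $\dim\pi^x(F)=\dim F$ for some $x\in E$.*

*(c) $\dim\{y\in\mathbb R^2:\dim\pi^y(E)<\tau\}\le1$.*

Part (a) contains the main theorem of Liu and Shen [LS, Theorem 1.3]. Parts (b) and (c) contain its pinned version [LS, Theorem 1.4]. In both one may take $\epsilon_0=\frac14\min\{\dim E,\,2-\dim E\}$.

In [LS] the second alternative in (b) is printed as $\overline{\dim}_M\pi^x(F)=\dim F$. Only "$\ge$" is meant, as the case of collinear $F$ shows, and our conclusion implies it.

### Previous work

Orponen [Or] proved $\dim S(E)\ge\frac12\dim E$. Liu and Shen gained $\epsilon_0$ by combining Bourgain's discretized sum–product theorem [B1], repeated use of the Balog–Szemerédi–Gowers theorem, a multiscale tube lemma and the Katz–Tao discretization of fractals. Further bounds are in [Sh, SW].

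Orponen, Shmerkin and Wang [OSW] obtained the sharp bound by bootstrapping the Furstenberg set estimate of [OS]. That estimate rests on Bourgain's projection theorem [B2]. Csörnyei and Stull [CS] improved the pinned bound for small sets of pins, using the Ren–Wang Furstenberg theorem.

For $\dim E\le1$, every earlier proof known to me that beats $\frac12\dim E$ depends on one of Bourgain's two theorems. The simplest proofs of those that I know are in [GKZ] and [ORSW].

### What is new

The sharp bounds are essentially those of [OSW]. The contribution here is the proof, which needs none of the results above. Theorem A follows quickly from this qualitative form of the "thin tubes" theorem of [OSW].

**Theorem B.** *Let $0<\sigma<s\le1$. Let $\mu$ be a compactly supported Borel probability measure on $\mathbb R^2$ with $\iint|w-x|^{-s}\,d\mu(w)\,d\mu(x)<\infty$. Then for $\mu\times\mu$-almost every $(x,y)$, either $\mu(\ell_{xy})>0$ or*
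$$\sup_{\delta>0}\ \delta^{-\sigma}\mu\{w:\operatorname{dist}(w,\ell_{xy})\le\delta\}<\infty .$$

The idea is as follows. If the tubes around a typical line $\ell_{xy}$ are too heavy, finite energy forces their mass to spread along the line. Near a point $z$ of the line, angles seen from $x$ and from $y$ differ by the factor $|z-y|/|z-x|$. This factor varies with $z$, which forces the radial projection of $\mu$ to scale like a power. An old argument of Marstrand forbids this for exponents below $1$.

For Theorems A and B we use only disintegration of measures and three textbook facts (see [Mat]).

* **Differentiation.** If $\alpha$ is a finite Borel measure on a circle and $g\in L^1(\alpha)$, the $\alpha$-averages of $g$ over shrinking centred arcs converge to $g$ almost everywhere.
* **Frostman's lemma.** If $X$ is Borel and $0<s<\dim X$, some probability measure with compact support in $X$ has bounded $s$-potential $x\mapsto\int|w-x|^{-s}d\mu(w)$. Such a measure vanishes on sets of dimension less than $s$.
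* **Mass distribution.** If $\beta(B(e,\delta))=O_e(\delta^\sigma)$ for $\beta$-almost every $e$, then sets of positive $\beta$-measure have dimension at least $\sigma$.

## 2. Proof of Theorem B

Rescale so that $K=\operatorname{supp}\mu$ has diameter at most $1$. Finite energy implies that $\mu$ has no atoms. Given a line $\ell$ and a point $p\in\ell\cap K$, define the tube and the double wedge
$$T(\delta)=\{w\in K:\operatorname{dist}(w,\ell)\le\delta\},\qquad W_p(\delta)=\{w\in K:\operatorname{dist}(w,\ell)\le\delta|w-p|\}.$$
Then $W_p(\delta)\subset T(\delta)$. Put $t(\delta)=\mu(T(\delta))$ and $m_p(\delta)=\mu(W_p(\delta))$. Call $\ell$ *heavy* if $\sup_\delta t(\delta)/\delta^\sigma=\infty$.

A *rational disc* is an open disc with rational centre and radius. Call $p$ a *good point of $\ell$* if $m_p(\delta)>0$ for all $\delta>0$ and the following hold.

* **(G1)** There is $C_p<\infty$ with $\int_{W_p(\delta)}|w-p|^{-s}d\mu(w)\le C_p\,m_p(\delta)$ for all $\delta>0$.
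* **(G2)** The limit $\kappa_p(U)=\lim_{\delta\to0}\mu(U\cap W_p(\delta))/m_p(\delta)$ exists for every rational disc $U$.

The lines through $x\in K$ form a circle, which we metrize by the absolute sine of the angle. Let $\alpha_x$ be the image of $\mu$ under $w\mapsto\ell_{xw}$. For closed balls in this metric,
$$\alpha_x(B(\ell,\delta))=m_x(\delta).$$

**Lemma 1.** *For $\mu$-almost every $x$ and $\alpha_x$-almost every $\ell$, the point $x$ is a good point of $\ell$, the function $\kappa_x$ extends to a probability measure carried by $\ell$, and $\kappa_x$-almost every $y$ is a good point of $\ell$.*

*Proof.* Fix $x\in K$ with finite $s$-potential. Disintegrate $\mu=\int\mu_\ell\,d\alpha_x(\ell)$, where $\mu_\ell$ is a probability measure on $\ell$. For $f\in L^1(\mu)$, differentiate the function $\ell\mapsto\int f\,d\mu_\ell$. This shows that for $\alpha_x$-almost every $\ell$, the $\mu$-average of $f$ over $W_x(\delta)$ tends to the finite limit $\int f\,d\mu_\ell$.

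Taking $f=|\cdot-x|^{-s}$ gives (G1). Taking $f=1_U$ gives (G2), with $\kappa_x=\mu_\ell$.

So $x$ is a good point of $\ell_{xy}$ for $\mu\times\mu$-almost every $(x,y)$. This is a Borel condition, since by right continuity it can be tested on rational $\delta$. By symmetry, $y$ is also a good point of $\ell_{xy}$ for almost every pair. Fubini's theorem and the disintegration give the last assertion. ∎

**Lemma 2.** *Let $x$ and $\ell$ be as in Lemma 1, and suppose that $\ell$ is heavy. Then*
$$D(\Lambda):=\limsup_{\delta\to0}\frac{m_x(\Lambda\delta)}{m_x(\delta)}\le\Lambda^\sigma\qquad\text{for all }\Lambda>1 .$$

*Proof.* **Step 1: the mass spreads along $\ell$.** This is a two-ends argument; a discretized relative appears in [OSW].

The function $t$ is bounded and upper semicontinuous, so $t(\delta)/\delta^\sigma$ attains its maximum over $[1/n,\infty)$ at some $\delta_n$. Since $\ell$ is heavy, $t(\delta_n)/\delta_n^\sigma\to\infty$ and $\delta_n\to0$. By maximality,
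$$t(L\delta_n)\le L^\sigma t(\delta_n)\qquad(L\ge1).\tag{1}$$

Let $p$ be a good point of $\ell$, let $L\ge1$, and let $0<\rho\le1$. The part of $T(L\delta_n)$ where $\rho/2<|w-p|\le\rho$ lies in $W_p(2L\delta_n/\rho)$. By (G1) and (1), its measure is at most $C_p\,\rho^s(2L/\rho)^\sigma t(\delta_n)$. Summing over $\rho,\rho/2,\rho/4,\dots$ gives
$$\mu\big(T(L\delta_n)\cap B(p,\rho)\big)\le C_p'\,L^\sigma\rho^{s-\sigma}\,t(\delta_n).\tag{2}$$

Now $T(\delta_n)\setminus B(x,1/L)\subset W_x(L\delta_n)$. By (2), the ball $B(x,1/L)$ holds at most half the mass of $T(\delta_n)$ when $L$ is large. So there is $L_0\ge1$ such that, for all $n$,
$$m_x(L\delta_n)\ge\tfrac12\,t(\delta_n)\qquad(L\ge L_0).\tag{3}$$

Let $y$ be a good point, and let $U$ be a rational disc with $y\in U\subset B(y,\rho)$. Compute $\kappa_x(U)$ along the sequence $L_0\delta_n$. By (2) and (3),
$$\kappa_x(U)\le2C_y'L_0^\sigma\rho^{s-\sigma}.$$
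Letting $\rho\to0$ gives $\kappa_x(\{y\})=0$. Since $\kappa_x$-almost every point is good, *$\kappa_x$ has no atoms*.

**Step 2: compare the views from two points.** Fix a good point $y\ne x$ and put $r(w)=|w-y|/|w-x|$. Let $z\in\operatorname{supp}\kappa_x\setminus\{x,y\}$ and $\eta>1$. Choose a rational disc $U\ni z$ on which $r(z)/\eta\le r\le\eta\,r(z)$. Then $\kappa_x(U)>0$, and the definition of the wedges gives
$$U\cap W_x\big(r(z)\delta/\eta\big)\ \subset\ U\cap W_y(\delta)\ \subset\ U\cap W_x\big(\eta\,r(z)\delta\big).$$
Take measures and apply (G2) at both $x$ and $y$. With $c(z)=\kappa_y(U)/\kappa_x(U)<\infty$, we get
$$\limsup_{\delta\to0}\frac{m_x(r(z)\delta/\eta)}{m_y(\delta)}\ \le\ c(z)\ \le\ \liminf_{\delta\to0}\frac{m_x(\eta\,r(z)\delta)}{m_y(\delta)}.\tag{4}$$
Moreover $c(z)>0$. Indeed, for a large fixed $L$ and $\delta=L\delta_n$, the ratio on the left is at least $1/(2L^\sigma)$ by (3) and (1).

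Now take two such points $z,z'$ with $\lambda:=r(z')/r(z)>1$. Dividing (4) for $z'$ by (4) for $z$ eliminates $m_y$:
$$D(\lambda\eta^{-2})\ \le\ \frac{c(z')}{c(z)}\ \le\ \liminf_{\delta\to0}\frac{m_x(\lambda\eta^2\delta)}{m_x(\delta)}.$$
The right side is at most $(\lambda\eta^2)^\sigma$. Otherwise iteration would give $m_x(\delta)=O(\delta^\sigma)$, contradicting (3) and $t(\delta_n)/\delta_n^\sigma\to\infty$. Since $D$ is nondecreasing, letting $\eta\to1$ gives
$$D(\lambda')\le\lambda^\sigma\qquad(1<\lambda'<\lambda).$$

Given $\Lambda>1$, choose the integer $k$ with $\lambda^{k-1}\le\Lambda<\lambda^k$. As $D$ is submultiplicative,
$$D(\Lambda)\le D(\Lambda^{1/k})^k\le\lambda^{k\sigma}\le(\lambda\Lambda)^\sigma .$$
By Step 1, $\operatorname{supp}\kappa_x$ has no isolated points. The function $r$ is continuous and at most two-to-one on $\ell\setminus\{x\}$. So we can choose $z,z'$ with $\lambda>1$ arbitrarily close to $1$, and the lemma follows. ∎

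The last ingredient is Marstrand's annulus argument, which shows that sets of dimension strictly between $0$ and $1$ do not have densities ([Ma]; see [Fa, Chapter 4]).

**Lemma 3.** *Let $\alpha$ be a finite Borel measure on a compact metric space, and let $0<\sigma<1$. Write $a_\theta(\delta)=\alpha(B(\theta,\delta))$. Only countably many $\theta\in\operatorname{supp}\alpha$ satisfy*
$$\limsup_{\delta\to0}a_\theta(\Lambda\delta)/a_\theta(\delta)\le\Lambda^\sigma\qquad\text{for all }\Lambda>1.$$

*Proof.* Fix $0<\varepsilon<1/3$ with $(\varepsilon/3)^\sigma>4\varepsilon$. We also have $\big(\frac{1-2\varepsilon}{1+\varepsilon}\big)^\sigma>1-3\varepsilon$. So for each such $\theta$ there is an integer $n$ such that, for all $\delta<1/n$,
$$a_\theta((1-2\varepsilon)\delta)\ge(1-3\varepsilon)\,a_\theta((1+\varepsilon)\delta),\qquad a_\theta(\varepsilon\delta)\ge4\varepsilon\,a_\theta(3\delta).$$

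Suppose two points $\theta,\theta'$ with the same $n$ are at distance $\delta\in(0,1/n)$. The ball $B=B(\theta,(1+\varepsilon)\delta)$ lies in $B(\theta',3\delta)$. It contains the disjoint balls $B(\theta,(1-2\varepsilon)\delta)$ and $B(\theta',\varepsilon\delta)$. Hence
$$\alpha(B)\ge(1-3\varepsilon)\,\alpha(B)+4\varepsilon\,\alpha(B),$$
which is impossible since $\alpha(B)>0$. So each $n$ accounts for finitely many points. ∎

*Proof of Theorem B.* By Lemmas 1–3, for $\mu$-almost every $x$ the heavy lines through $x$ form a countable set, up to an $\alpha_x$-null set. Since $\alpha_x(\{\ell\})=\mu(\ell)$, the heavy lines with $\mu(\ell)=0$ form an $\alpha_x$-null set. Now apply Fubini's theorem. ∎

## 3. Proof of Theorem A

**Corollary 4.** *Let $X,Y\subset\mathbb R^2$ be Borel, with $X$ not contained in a line. If $0<s<\dim X$ and $s\le\min\{\dim Y,1\}$, then $\dim\pi^x(Y)\ge s$ for some $x\in X$.*

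*Proof.* As in [OSW], we first dispose of lines. Let $s_0=\sup_\ell\dim(Y\cap\ell)$, and choose lines $\ell_k$ with $\dim(Y\cap\ell_k)\to s_0$. Among three non-collinear points of $X$, some point $x$ lies off $\ell_k$ for infinitely many $k$. On those lines $\pi^x$ is locally bi-Lipschitz, so $\dim\pi^x(Y)\ge s_0$. We may therefore assume $s_0<s$.

Fix a Frostman measure $\mu_X$ on $X$ with bounded $s$-potential. Given $s_0<\sigma<s'<s$, take a Frostman measure $\mu_Y$ on $Y$ with bounded $s'$-potential. It vanishes on every line.

The measure $\mu=\frac12(\mu_X+\mu_Y)$ has finite $s'$-energy. It has no atoms, so only countably many lines have positive $\mu$-measure, and $\mu_Y$-almost every $y$ avoids them all. By Theorem B, for $\mu_X\times\mu_Y$-almost every $(x,y)$ the $\delta$-neighbourhood of $\ell_{xy}$ has $\mu_Y$-measure $O_{x,y}(\delta^\sigma)$.

Apply the mass distribution principle to the image of $\mu_Y$ under $\pi^x$. It gives $\dim\pi^x(Y)\ge\sigma$ for $\mu_X$-almost every $x$. Let $\sigma\uparrow s$ along a sequence, keeping $\mu_X$ fixed. ∎

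*Proof of (a).* Apply Corollary 4 with $X=Y=E$, and let $s\uparrow\tau$. ∎

*Proof of (b).* If $F$ lies in a line, any $x\in E$ off that line satisfies the second alternative. If $\dim F<\tau$, apply Corollary 4 with $(X,Y,s)=(E,F,\dim F)$. This gives the second alternative, with equality because $\pi^x$ is locally Lipschitz. In the remaining case, apply Corollary 4 with $(X,Y,s)=(F,E,u)$. ∎

*Proof of (c).* Let $0<u<s<\tau$, and take a compact $Y\subset E$ with $\dim Y\ge s$. The set $X=\{y:\mathcal H^u(\pi^y(Y))=0\}$ contains every $y$ with $\dim\pi^y(E)<u$. It is Borel, because for each rational disc $U$ the function $y\mapsto\mathcal H^u_\infty(\pi^y(Y\cap\overline U))$ is upper semicontinuous off $\overline U$.

If $\dim X>1$, Corollary 4 gives $y\in X$ with $\dim\pi^y(Y)\ge s>u$, a contradiction. So $\dim X\le1$. Let $u\uparrow\tau$ along a sequence. ∎

The bound in (a) is sharp. If $A\subset\mathbb R$ is a Borel additive subgroup, all slopes determined by $E=\{(a,a^2):a\in A\}$ lie in $A$. Such subgroups exist in every dimension in $(0,1)$, by a theorem of Erdős and Volkmann.

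## 4. Supplement: the four-pencil estimate

Liu and Shen derived their radial projection theorems from a single-scale estimate, which they showed to be equivalent to the discretized sum–product theorem [LS, Theorems 1.7 and 1.9]. Sections 2 and 3 neither use this estimate nor yield it. For completeness we prove it here without assuming any sum–product or projection theorem. This section streamlines known methods.

Let $|X|_\delta$ be the least number of balls of radius $\delta$ needed to cover $X$, and let $Q=[0,1]^2$.

**Theorem C.** *For every $0<\sigma<1$ there is $\epsilon>0$ such that the following holds for $0<\delta<\epsilon$. Let $p_1,\dots,p_4\in B(0,\delta^{-\epsilon})$ satisfy $|p_i-p_j|\ge\delta^\epsilon$ and $\operatorname{dist}(\ell_{p_ip_j},Q)\ge\delta^\epsilon$ for $i\neq j$. Suppose that no line passes within $\delta^\epsilon$ of all four points. If $G\subset Q$ and*
$$|\pi^{p_i}(G)\cap B(e,r)|_\delta\le\delta^{-\epsilon}(r/\delta)^\sigma\qquad(1\le i\le4,\ e\in S^1,\ r\ge\delta),$$
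*then $|G|_\delta\le\delta^{-2\sigma+\epsilon}$.*

Taking $G$ to be the part of $Q$ covered by all four pencils gives [LS, Theorem 1.7].

*Proof.* Otherwise there is a sequence of counterexamples with $\epsilon\to0$. Write $a\lessapprox b$ for $a\le\delta^{-o(1)}b$ along this sequence, uniformly in all points and parameters. Write $a\approx b$ for $a\lessapprox b\lessapprox a$, and $a\doteq b$ for $|a-b|\lessapprox\delta$.

Put $N=\delta^{-\sigma}$. Call $X\subset\mathbb R$ *small* if $|X|_\delta\lessapprox N$, and call $H\subset\mathbb R^2$ *large* if $|H|_\delta\gtrapprox N^2$. We use two standard results ([TV]; see [ORSW, §2.2] for covering numbers).

* **Plünnecke–Ruzsa (PR).** If $k$ is fixed and $|X+Y_i|_\delta\lessapprox|X|_\delta$ for $i\le k$, then $|{\pm Y_1}\pm\dots\pm Y_k|_\delta\lessapprox|X|_\delta$.
* **Balog–Szemerédi–Gowers (BSG).** Let $H\subset A\times B$ be large, and let $A$, $B$ and $\{a+b:(a,b)\in H\}$ be small. Then there are $A'\subset A$ and $B'\subset B$ with $H\cap(A'\times B')$ large and $A'+B'$ small.

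**Step 0: coordinates.** Along a subsequence, each triangle formed by three of the $p_i$ has area either $\approx1$ or at most $\delta^c$, for a fixed $c>0$. Any two of these triangles share a side, so at most one is of the second kind. Relabel so that $p_1p_2p_3$ and $p_1p_2p_4$ have area $\approx1$.

Let $\beta_1,\beta_2,\beta_3$ be barycentric coordinates for $p_1p_2p_3$, and use the projective coordinates $(x,y)=(\beta_1/\beta_3,\beta_2/\beta_3)$. On $Q\cup\{p_3,p_4\}$ we have $|\beta_3|\approx1$, so distances there change by factors $\approx1$. The points $p_3,p_4$ become $0$ and some $q=(u,v)$. On $Q$,
$$|x|\approx|y|\approx|x-u|\approx|y-v|\approx|xv-yu|\approx1,$$
since each is comparable to the area of a triangle formed by a point of $Q$ and two of the $p_i$.

Up to bi-Lipschitz factors $\approx1$, the four radial projections become $y$, $x$, $y/x$ and $(y-v)/(x-u)$. Each of these maps $G$ to a small set. After rounding we may assume that $G$ is a large subset of $A\times B$, where $A,B\subset\delta\mathbb Z$ are small and $\#(B\cap I)\lessapprox N|I|^\sigma$ for intervals $I$ of length at least $\delta$.

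**Step 1: linear projections.** For $z=(x,y)$ put $L_z(x',y')=y'-(y/x)x'$.

*Claim. Every large $H\subset G$ has a large subset $H_0$ such that, for each $z\in H_0$, the form $L_z$ maps some large subset of $H$ to a small set.*

By Cauchy–Schwarz, there are $\gtrapprox N^3$ pairs $z=(x,y)$, $z'=(x',y')$ in $H$ whose slopes from $q$ lie in a common $\delta$-interval. For each pair choose $m\in\delta\mathbb Z$ with $z'-q\doteq m(z-q)$.

Either $(x,x')$ or $(y,y')$ determines $m$ up to $\lessapprox1$ choices. Let $f(m)$ and $g(m)$ count the pairs $(x,x')$ and $(y,y')$ that occur with $m$. Then $\sum f\lessapprox N^2$ and $\sum g\lessapprox N^2$, and at most $f(m)g(m)$ pairs $(z,z')$ have ratio $m$.

So for a suitable $\eta\approx1$, at least half the pairs have ratio in the small set $M=\{m:f(m)\ge\eta N\}$. Keep only these. As $L_z(z)=0$, they satisfy
$$L_z(z')\doteq(1-m)L_z(q),\qquad m\in M.\tag{5}$$

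Sort the pairs into $\lessapprox N$ classes by the $\delta$-interval containing $y/x$. Discard the classes of less than half the average size. Within a class, $z'$ determines $z$ up to $\lessapprox1$ choices, because the lines from $z$ to $0$ and to $q$ meet at an angle $\approx1$. So the points $z'$ of a surviving class form a large set. By (5), $L_z$ maps this set to a small set for every $z$ in the class.

Each $z$ occurs in $\lessapprox N$ pairs, so the surviving points $z$ form a large set $H_0$. This proves the claim.

**Step 2: an approximate ring.** Apply the claim to $G$, pick one resulting point $(x,y)$, and apply BSG to $-(y/x)A$ and $B$. We obtain $A'\subset A$ and $B'\subset B$ with $H=G\cap(A'\times B')$ large. By PR, $A'+A'$ and $B'+B'$ are small.

Now apply the claim to $H$. For each $z=(x,y)\in H_0$ there is a set $\Sigma\subset H$ of $\gtrapprox N$ points on which $L_z$ varies by at most $\delta$. Following [B2], consider the translates $w+\Sigma$ with $w\in A'\times B'$. They lie in $(A'+A')\times(B'+B')$, which has $\lessapprox N^2$ points. They are disjoint when the values $L_z(w)$ differ by more than $\delta$. Hence $L_z(A'\times B')$ is small, and so is its dilate $(x/y)B'-A'$.

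Some vertical line contains $\gtrapprox N$ points of $H_0$. Let $T_0\subset B'$ be their ordinates, and fix $y_0\in T_0$. By PR with $X=-A'$, the set $B'+(y/y_0)B'$ is small for every $y\in T_0$. Thus $T=T_0/y_0$ consists of numbers of size $\approx1$ and satisfies
$$1\in T,\qquad\#T\approx N,\qquad\#(T\cap I)\lessapprox N|I|^\sigma\ \ (|I|\gtrapprox\delta),\qquad T+tT\text{ is small for all }t\in T.$$
In particular, for $r\gtrapprox\delta$ the set $T$ has an $r$-separated subset of $\gtrapprox r^{-\sigma}$ points.

**Step 3: no such $T$ exists.** This is the argument of Guth, Katz and Zahl [GKZ], which follows Garaev. Fix $\gamma>0$ with $(1-2\gamma)\min\{2\sigma,1\}>\sigma$. Put $\Delta=\delta^{1-2\gamma}$, $V_1=T-T$, $V_2=V_1+V_1$ and
$$R_k=\{d_1/d_2:\ d_1,d_2\in V_k,\ |d_2|\ge\delta^\gamma\}\qquad(k=1,2).$$

Let $\theta=d_1/d_2\in R_2\cap[-2,2]$ and $r=\delta/|d_2|$, so that $\delta\lessapprox r\le\delta^{1-\gamma}$. By PR, the set $T+(d_2T+d_1T)$ is small. The set in parentheses has diameter $\lessapprox|d_2|$, so the whole sum contains $\gtrapprox|d_2|^{-\sigma}$ translates of it that are more than $2\delta$ apart. Therefore
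$$|T+\theta T|_r=|d_2T+d_1T|_\delta\lessapprox N|d_2|^\sigma=r^{-\sigma}.\tag{6}$$

Take $\gtrapprox\delta^{-\gamma\sigma}$ points $b\in T$ that are $\delta^\gamma$-separated. Each set $T+\theta b$ has $r$-covering number $\gtrapprox r^{-\sigma}$, so by (6) two of them come within $2r$ of each other. That is, $|a+\theta b-a'-\theta b'|\le2r$ for some $a,a',b,b'\in T$ with $|b-b'|\ge\delta^\gamma$. Hence $\operatorname{dist}(\theta,R_1)\le2\Delta$.

Let $h=\max_{\theta\in[0,1]}\operatorname{dist}(\theta,R_1)$. Since $0\in R_1$, we have $h\le1$. The maps $\theta\mapsto\theta/2$ and $\theta\mapsto(\theta+1)/2$ send $R_1$ into $R_2$, and their images of $[0,1]$ cover $[0,1]$. So $h\le h/2+2\Delta$, that is, $h\le4\Delta$. As $R_1\subset R_2$, estimate (6) now gives
$$|T+\theta T|_\Delta\lessapprox N\qquad\text{for every }\theta\in[0,1].$$

Choose $a,a',b,b'\in T$ and $\theta\in[0,1]$ uniformly and independently. By the last bound and Cauchy–Schwarz,
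$$P:=\mathbb P\big(|a-a'+\theta(b-b')|\le2\Delta\big)\gtrapprox\delta^\sigma .$$
On the other hand, $\rho=\max\{|a-a'|,|b-b'|\}$ satisfies $\mathbb P(\rho\le r)\lessapprox r^{2\sigma}$ for $r\ge\delta$. Integrating first in $\theta$ and then summing over dyadic values of $\rho$ gives
$$P\lessapprox\mathbb E\min\{1,\Delta/\rho\}\lessapprox\Delta^{\min\{2\sigma,1\}}.$$
This contradicts the choice of $\gamma$. ∎
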